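\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}

\title{A Discrete Circular Maximal Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue on $\Z^2$ of Bourgain's circular maximal theorem. The averages are taken over the lattice points within distance $r^{-\theta}$ of the circle of radius $r$. For $0<\theta\le 3-2\sqrt2$, the maximal function is bounded on $\ell^p(\Z^2)$ exactly when $p>\frac2{1-\theta}$. For every $\theta<\frac13$ it is bounded in an explicit range that contains all $p\ge5$. When the centers range over $\R^2$, we obtain the sharp exponent for all $\theta<\frac13$. A pointwise ergodic theorem for $\Z^2$-actions follows.
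\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Write $\sigma_r$ for the normalized arc length on the circle of radius $r$ about the origin, and put
\[
\mathcal Mg(x)=\sup_{r>0}|g*\sigma_r(x)|,\qquad x\in\R^2 .
\]
Stein \cite{St} bounded the corresponding operator on $\R^d$ for $d\ge3$. The planar case, where the $L^2$ estimate fails, is due to Bourgain \cite{Bo}.

\begin{theorem}\label{T:B}
The operator $\mathcal M$ is bounded on $L^p(\R^2)$ for $2<p\le\infty$.
\end{theorem}

Magyar, Stein, and Wainger \cite{MSW} found a discrete counterpart of Stein's theorem.

\begin{theorem}\label{T:MSW}
For $d\ge5$, the maximal average over the spheres $\{y\in\Z^d:|y|^2=n\}$, $n\in\mathbb N$, is bounded on $\ell^p(\Z^d)$ for $\frac d{d-2}<p\le\infty$.
\end{theorem}

The literal planar version is false for every finite $p$. A circle of radius $r$ carries only $r^{o(1)}$ lattice points, so a point mass is a counterexample. For annuli of width one, the discrete maximal function is controlled directly by $\mathcal M$, and the lattice plays no role. The problem of a discrete circular maximal theorem therefore concerns annuli whose width tends to zero. For $0<\theta<1$ let
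\[
S_r=\{y\in\Z^2:\ ||y|-r|\le r^{-\theta}\},
\]
and for $f:\Z^2\to\mathbb C$ and $x\in\R^2$ define
\[
Mf(x)=\sup_{r\ge1}\ r^{\theta-1}\sum_{y\in\Z^2:\ ||x-y|-r|\le r^{-\theta}}|f(y)|.
\]
We use Sierpi\'nski's estimate, whose proof by Poisson summation is uniform in the center:
\begin{equation}\label{E:Sier}
\#(\Z^2\cap B(x,r))=\pi r^2+O(r^{2/3}),\qquad x\in\R^2,\ r\ge1 .
\end{equation}
For $\theta<\frac13$ it gives $\#S_r\sim4\pi r^{1-\theta}$ and $\|Mf\|_\infty\lesssim\|f\|_\infty$. Thus on $\Z^2$ the operator $M$ is, up to constants, the maximal average over the sets $S_r$. Set
\[
p_\theta=\frac2{1-\theta},\qquad q_\theta=\max\Big\{\frac2{1-\theta},\ \frac{3+\theta}{2-4\theta}\Big\}.
\]
Then $q_\theta<5$ for $\theta<\frac13$, and $q_\theta=p_\theta$ for $\theta\le3-2\sqrt2=0.1715\ldots$. Our main result is the following.

\begin{theorem}\label{T:Z}
Let $0<\theta<\frac13$ and $p>q_\theta$. Then
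\[
\|Mf\|_{\ell^p(\Z^2)}\lesssim_{\theta,p}\|f\|_{\ell^p(\Z^2)} .
\]
This fails for $p\le p_\theta$. In particular, for $0<\theta\le3-2\sqrt2$ the operator $M$ is bounded on $\ell^p(\Z^2)$ if and only if $p>\frac2{1-\theta}$.
\end{theorem}

The proof passes through a second theorem, which is sharp for all $\theta<\frac13$.

\begin{theorem}\label{T:R}
Let $0<\theta<\frac13$. Then $M$ is bounded from $\ell^p(\Z^2)$ to $L^p(\R^2)$ if and only if $p>\frac2{1-\theta}$.
\end{theorem}

\section{Discussion of Results}

Theorem \ref{T:MSW} was extended to the endpoint by Ionescu \cite{Io}, in the restricted weak type sense, and by Lai and Liu \cite{LL}. Magyar \cite{Ma} proved the associated pointwise ergodic theorem, and Hughes \cite{Hu} treated sparse sets of radii, including some in dimension four. The work closest to ours is that of Iosevich, Langowski, Mirek, and Szarek \cite{ILMS}. They reach dimension three by replacing spheres with the sets $\sum_{i\le3}\lfloor|y_i|^c\rfloor=n$, which lie in shells of radius $r$ and width about $r^{1-c}$. For $1<c<\frac{11}{10}$ they prove maximal and ergodic theorems in the range $p>\frac{11-4c}{11-7c}$, which contains $p=2$. In the plane the necessary condition excludes $p=2$, so an $\ell^2$ bound for the error term cannot be the starting point.

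The number of points in $S_r$ has been studied for its own sake; see, for example, \cite{HR}. We know of no earlier bound for $M$ on $\ell^p(\Z^2)$ with $p<\infty$ and $\theta>0$.

Both theorems follow from restricted weak type estimates in which the scales are split at a threshold depending on the level, as in \cite{Io}. Let $F\subset\Z^2$ be finite and let $R$ be dyadic. Throughout the paper,
\[
\eps=R^{-\theta},\qquad K=R\eps,\qquad N(x,r,w)=\#\{y\in F:\ ||x-y|-r|\le w\}.
\]
A full annulus at scale $R$ has about $K$ points, and $R^2=K^{p_\theta}$. In \S3 we define a set $E(\alpha,R)$. It consists of the centers where $M1_F$ has size $\alpha$, this size is reached at scale $R$, and low frequencies do not account for it. For $\alpha\ge R^{-3/4}$ we show
\begin{align}
|E(\alpha,R)|&\lap\big(K^{-1}\alpha^{-4}+RK^{-5/2}\alpha^{-5}\big)\#F,\label{E:FR}\\
\#(E(\alpha,R)\cap\Z^2)&\lap\big(R^{3\theta-1}\alpha^{-4}+R^{3(3\theta-1)/2}\alpha^{-5}\big)\#F.\label{E:FZ}
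\end{align}
These estimates handle the large scales. Their proof writes circular means as wave propagators, as in \cite{MSS}, and applies refined decoupling for the cone. Maldague and Ortiz \cite{MO} use that tool for well-spaced circles. Here the lattice enters through the heights of the wave packets, which are abnormally large in directions close to short integer vectors.

For the small scales we study
\[
X(k)=\{x\in\R^2:\ N(x,r,\eps)\ge k\text{ for some }r\in[R,2R]\}.
\]
Trivially,
\begin{equation}\label{E:triv}
|X(k)|+\#(X(k)\cap\Z^2)\lesssim R^2\,\#F\qquad(k>0).
\end{equation}
For every small $\gamma>0$ we prove
\begin{equation}\label{E:inc}
|X(k)|\lesssim R^{C\gamma}R^2\eps\,k^{-2}\,\#F\qquad(k\ge R^{3\gamma}),
\end{equation}
together with a variant for lattice centers. The observation behind \eqref{E:inc} is that circles centered on a fixed line become straight lines under a quadratic change of variables, and distinct centers give distinct slopes. This makes available the two-ends Furstenberg inequality of Wang and Wu \cite{WW}, which rests on \cite{OS,RW}. The two-ends reduction is Wolff's \cite{Wo}, and its pairing with refined decoupling also comes from \cite{WW}.

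Theorem \ref{T:Z} and its proof give the following ergodic theorem.

\begin{corollary}\label{C:erg}
Let $T_1,T_2$ be commuting invertible measure preserving transformations of a probability space, with invariant $\sigma$-algebra $\mathcal I$. If $0<\theta<\frac13$, $p>q_\theta$ and $f\in L^p$, then
\[
\lim_{r\to\infty}\frac1{\#S_r}\sum_{y\in S_r}f(T_1^{y_1}T_2^{y_2}z)=\mathbb E(f|\mathcal I)(z)\qquad\text{for almost every }z.
\]
\end{corollary}

For $3-2\sqrt2<\theta<\frac13$ we do not determine whether $M$ is bounded on $\ell^p(\Z^2)$ when $p_\theta<p\le q_\theta$. We prove no positive result for $\theta\ge\frac13$.

Section 3 decomposes the averages and states the two results we quote from restriction theory. Estimates \eqref{E:FR} and \eqref{E:FZ} are proved in \S4, and \eqref{E:inc} in \S5. The bounds of Theorems \ref{T:R} and \ref{T:Z} are deduced in \S6 and \S7, and Corollary \ref{C:erg} in \S8. The necessary conditions are in \S9.

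From now on $0<\theta<\frac13$. Implicit constants may depend on $\theta$, $p$ and the auxiliary small parameters, but never on $F$, $R$ or $\alpha$. The constant $C$ in an exponent such as $C\gamma$ depends at most on $\theta$ and $p$. We write $a\lap b$ if $a\lesssim_\eta R^\eta b$ for all $\eta>0$, and $e(t)=e^{2\pi it}$. In \S\S3--5 we assume that $R$ is large; bounded $R$ is covered by \eqref{E:triv}.

\section{Decomposition of the Annular Averages}

Let $\mu=\sum_{y\in F}\delta_y$. Fix a positive radial Schwartz function $\phi$ with $\int\phi=1$ and $\hat\phi$ supported in $B(0,1)$, and put $\phi_\eps=\eps^{-2}\phi(\cdot/\eps)$. For $r\in[R,2R]$ we have $\sigma_r*\phi_\eps\gtrsim K^{-1}$ within distance $\eps$ of the circle of radius $r$. Hence
\begin{equation}\label{E:maj}
K^{-1}N(x,r,\eps)\lesssim\mu*\sigma_r*\phi_\eps(x).
\end{equation}
Fix a radial Schwartz function $h$ with $\hat h=1$ on $B(0,1)$ and $\hat h=0$ off $B(0,2)$. Then
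\begin{equation}\label{E:dec}
\mu*\sigma_r*\phi_\eps=\mu*\sigma_r*\phi_\eps*h+\sum_{\eps/2\le w\le1/2}U_w(\cdot,r),
\end{equation}
where $w$ is dyadic and
\begin{equation}\label{E:U}
U_w(x,r)=\int\hat\mu(\xi)\hat\sigma_1(r\xi)b_w(w\xi)e(x\cdot\xi)\,d\xi .
\end{equation}
The functions $b_w(\xi)=(\hat h(\xi)-\hat h(2\xi))\hat\phi(\eps\xi/w)$ are supported in $\frac12\le|\xi|\le2$ and are uniformly smooth.

Let $H(z)=(1+|z|)^{-10}$ and $\mathcal L=\mathcal M(\mu*H)$. The first term on the right of \eqref{E:dec} is $O(\mathcal L)$. Also $\mathcal L(x)\approx\mathcal L(x')$ when $|x-x'|\le2$. Theorem \ref{T:B} therefore gives
\begin{equation}\label{E:low}
\|\mathcal L\|_{L^p(\R^2)}^p+\|\mathcal L\|_{\ell^p(\Z^2)}^p\lesssim\#F,\qquad 2<p<\infty .
\end{equation}
For a small constant $c$ and $0<\alpha\lesssim1$, define
\[
E(\alpha,R)=\{x\in X(\alpha K):\ M1_F(x)\le2\alpha,\ \mathcal L(x)\le c\alpha\}.
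\]
Then
\begin{equation}\label{E:cover}
\{\alpha<M1_F\le2\alpha\}\subset\{\mathcal L>c\alpha\}\cup\bigcup_{R\ge1}E(\alpha,R).
\end{equation}

We use two elementary facts about lattice points. First, the lattice points of a convex set are either collinear or at most six times its area in number, as one sees by triangulating their convex hull. Second, for a unit vector $\omega$ put
\[
m(\omega;w,\ell)=\#\{j\in\Z^2:\ |j\cdot\omega|\le1/w,\ |j\cdot\omega^\perp|\le1/\ell\}.
\]
Poisson summation, applied to a band-limited majorant, gives for every $x\in\R^2$
\begin{equation}\label{E:rect}
\#\{y\in\Z^2:\ |(y-x)\cdot\omega|\le w,\ |(y-x)\cdot\omega^\perp|\le\ell\}\lesssim w\ell\,m(\omega;w,\ell).
\end{equation}

The first result we quote is refined decoupling for the cone \cite[Theorem 9]{G6}; see also \cite[Theorem A.1]{Ha}. It derives from \cite{BD,GIOW}. Cover the $O(\lambda^{-1})$-neighborhood of $\{(\xi,|\xi|):|\xi|\approx1\}$ by the standard boxes $\tau$, of dimensions about $1\times\lambda^{-1/2}\times\lambda^{-1}$. For each $\tau$, tile $\R^3$ by dual planks $T$ of dimensions $1\times\lambda^{1/2}\times\lambda$.

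\begin{theorem}\label{T:dec}
Let $\eta>0$ and let $\delta>0$ be small enough. Let $\mathbb W$ be a set of planks. For $T\in\mathbb W$, let $f_T$ have Fourier support in the corresponding $\tau$ and satisfy $|f_T|\lesssim_n\lambda^{-n}\|f_T\|_2$ off $\lambda^\delta T$ for every $n$. Suppose that the norms $\|f_T\|_6$ agree up to a factor $2$. Let $Y$ be a union of disjoint unit balls inside a ball of radius $O(\lambda)$, each meeting at most $\mathfrak m\ge1$ of the sets $2\lambda^\delta T$, $T\in\mathbb W$. Then
\[
\int_Y\Big|\sum_{T\in\mathbb W}f_T\Big|^6\lesssim\lambda^\eta\,\mathfrak m^2\sum_{T\in\mathbb W}\|f_T\|_6^6 .
\]
\end{theorem}

The second is the planar two-ends Furstenberg inequality \cite[\S2]{WW}.

\begin{theorem}\label{T:WW}
Let $0<\eta_2<\eta_1<1$. Consider a family of lines in $\R^2$ with $\delta$-separated directions. For each line $l$, let $Y(l)$ be a union of $\delta$-balls in the unit disc and in the $\delta$-neighborhood of $l$, with $|Y(l)|\ge\Lambda\delta$. Suppose that $|Y(l)\cap J|\lesssim\delta^{\eta_2}|Y(l)|$ for every $\delta\times\delta^{\eta_1}$ tube $J$. Then
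\[
\Big|\bigcup_lY(l)\Big|\gtrsim\delta^{C\eta_1}\Lambda^{1/2}\sum_l|Y(l)|,
\]
where $C$ is absolute.
\end{theorem}

\section{Level Set Estimates for $U_w$}

This section proves \eqref{E:FR} and \eqref{E:FZ}. Fix $R^{-1/3}\le w\le1$ and set
\[
\lambda=R/w,\qquad\ell=(Rw)^{1/2},\qquad\rho=(Rw^3)^{-1}=(w\ell)^{-2}\le1 .
\]
Note that $\lambda^{1/2}=\ell/w$. Let $\Omega$ be a maximal $\lambda^{-1/2}$-separated set of unit vectors. For $\omega\in\Omega$ put $m_\omega=m(\omega;w,\ell)$ and
\[
D_\omega=\big\{\xi:\ \tfrac12\le w|\xi|\le2,\ \big|\xi/|\xi|-\omega\big|\le2\lambda^{-1/2}\big\}.
\]
The next lemma controls the directions in which $m_\omega$ is large.

\begin{lemma}\label{L:arith}
For $m_0\ge24$ and $\xi\in\R^2$,
\begin{align}
\sum_{\omega:\,m_\omega>m_0}m_\omega&\lesssim w^{-2}m_0^{-1}\log R,\label{E:a}\\
\sum_{i\in\Z^2}\sum_{\omega}m_\omega1_{D_\omega}(\xi+i)&\lesssim w^{-2}\log R.\label{E:b}
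\end{align}
\end{lemma}

\begin{proof}
The rectangle defining $m_\omega$ has area at most $4$ and lies in $B(0,2/w)$. If $m_\omega>m_0$, its lattice points are therefore the multiples of one primitive vector $v$, and $|v|\lesssim(wm_0)^{-1}$. A multiple $gv$, $g\ge1$, lies in the rectangle only if the line $\R v$ makes an angle $O((g|v|\ell)^{-1})$ with $\omega$. Since $g|v|\le2/w$, this happens for $O((g|v|w)^{-1})$ directions $\omega\in\Omega$. Summing over $g\le2/w$ and $0<|v|\lesssim(wm_0)^{-1}$ gives \eqref{E:a}.

For \eqref{E:b}, note that the $D_\omega$ have bounded overlap. If $\xi+i\in D_\omega$ and $j$ is counted by $m_\omega$, then
\[
|j\wedge(\xi+i)|\lesssim(w\ell)^{-1}+w^{-2}\lambda^{-1/2}\lesssim1 .
\]
It thus suffices to count the pairs $(i,j)$ with $|j|,|\xi+i|\le2/w$ that satisfy this condition. There are $O(w^{-2})$ with $j=0$. If $j=gv$ with $v$ primitive, the integer $j\wedge i$ takes $O(1)$ values. Each value confines $i$ to a line whose lattice points are $|v|$ apart. This leaves $O((w|v|)^{-1})$ choices of $i$. The sum over $g|v|\le2/w$ is $O(w^{-2}\log R)$.
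\end{proof}

\begin{prop}\label{P:level}
Let $U_w$ be as in \eqref{E:U} and let $R^{-1}\le\alpha\le A\lesssim1$. The set of $x\in\R^2$ with
\[
\sup_{R/2\le r\le4R}|U_w(x,r)|\ge\alpha\qquad\text{and}\qquad\sup_{R/4\le r\le8R}N(x,r,w)\le ARw
\]
meets $\lap(A/\alpha)^2\big(\rho\alpha^{-4}+\rho^{3/2}\alpha^{-5}\big)\#F$ squares of the grid of side $w$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a wave.} The kernel of $U_w(\cdot,r)$ decays rapidly beyond distance $5R$. We may therefore restrict $x$ to a square $Q$ of side $R$, replace $F$ by $F\cap20Q$, and sum over $Q$ at the end. Now $\#F\lesssim R^2$.

Insert into \eqref{E:U} the first two terms of the asymptotic expansion of $\hat\sigma_1(r\xi)=J_0(2\pi r|\xi|)$. By periodicity and Parseval's identity, the remainder contributes
\[
O\Big(\lambda^{-5/2}\int_{|\xi|\le2/w}|\hat\mu|\Big)=O\big(\lambda^{-5/2}w^{-2}(\#F)^{1/2}\big)=O(R^{-3/2}).
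\]
What remains is a sum of four terms, each a bounded function of $r$ times $V(x,\pm r)$, where
\[
V(x,t)=\lambda^{-1/2}\int\hat\mu(\xi)b(w\xi)e(x\cdot\xi+t|\xi|)\,d\xi
\]
and $b$ has the same support and smoothness as $b_w$. We treat the four terms separately. Thus we are given $n$ points $z_\nu=(x_\nu,t_\nu)$, with the $x_\nu\in Q$ in distinct grid squares, such that
\[
R/2\le|t_\nu|\le4R,\qquad|V(z_\nu)|\gtrsim\alpha,\qquad\sup_{R/4\le r\le8R}N(x_\nu,r,w)\le ARw .
\]
We must bound $n$.

\emph{Step 2: removal of resonant directions.} Take a smooth angular partition of unity at scale $\lambda^{-1/2}$, and split $V=\sum_\omega V_\omega$ so that $V_\omega$ has spatial frequencies in $D_\omega$. Let $\chi$ be a Schwartz function with $\chi\ge1$ on $[-4,4]$ and $\hat\chi$ supported in $[-1,1]$. Put $v_\omega=\chi(t/R)V_\omega$.

On $D_\omega$ the function $R(|\xi|-\xi\cdot\omega)$ is bounded, as are its derivatives at the scales of $D_\omega$. Since $\lambda^{-1/2}|D_\omega|\approx(Rw)^{-1}$, integration by parts gives, for every $s$,
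\begin{equation}\label{E:ker}
|v_\omega(x,t)|\lesssim_s\frac1{Rw}\sum_{y\in F}\Big(1+\frac{|t|}R+\frac{|(x-y)\cdot\omega+t|}w+\frac{|(x-y)\cdot\omega^\perp|}\ell\Big)^{-s}.
\end{equation}
By \eqref{E:rect}, $\|v_\omega\|_\infty\lesssim\lambda^{-1/2}m_\omega$. By \eqref{E:a}, the directions with $m_\omega>m_0$ contribute $O(\rho^{1/2}m_0^{-1}\log R)$ in total. Choose
\[
m_0=C\big(1+\rho^{1/2}\alpha^{-1}\log R\big)
\]
with $C$ large. Then $v=\sum_{m_\omega\le m_0}v_\omega$ satisfies $|v(z_\nu)|\gtrsim\alpha$.

Plancherel's theorem gives $\|v_\omega\|_2^2\lesssim w\int_{D_\omega}|\hat\mu|^2$. The function $\hat\mu$ is $\Z^2$-periodic, and its square integral over a period is $\#F$. So \eqref{E:b} yields
\begin{equation}\label{E:L2}
\sum_{m_\omega\le m_0}\|v_\omega\|_\infty^2\|v_\omega\|_2^2\lesssim\lambda^{-1}m_0\,w\sum_\omega m_\omega\int_{D_\omega}|\hat\mu|^2\lap R^{-1}m_0\,\#F .
\end{equation}

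\emph{Step 3: multiplicity of wave packets.} For each $\omega$, tile $\R^3$ by planks $T$ on which $x\cdot\omega+t$, $x\cdot\omega^\perp$ and $t$ range over intervals of lengths $w$, $\ell$ and $R$. Let $\{\psi_T\}$ be a Schwartz partition of unity adapted to this tiling, with Fourier supports in a small multiple of the dual box. Set $v_T=\psi_Tv_\omega$. After dilation by $w^{-1}$, these functions have the Fourier supports required in Theorem \ref{T:dec}. Moreover,
\begin{equation}\label{E:pack}
\|v_T\|_\infty\lesssim\|v_\omega\|_\infty,\qquad\sum_T\|v_T\|_2^2\lesssim\|v_\omega\|_2^2 .
\end{equation}

Fix a small $\delta>0$ and put $B_\nu=B(z_\nu,\lambda^\delta w)$. We claim that
\begin{equation}\label{E:mult}
\sum_{T:\ 2\lambda^\delta T\cap2B_\nu\ne\emptyset}\|v_T\|_\infty\lesssim\lambda^{6\delta}A,
\end{equation}
where the sum runs over all directions. For such a plank, the decay of $\psi_T$ and \eqref{E:ker} bound $\|v_T\|_\infty$, up to an error $O(\lambda^{-100})$, by $O((Rw)^{-1})$ times the number of $y\in F$ with
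\[
|(x_\nu-y)\cdot\omega+t_\nu|\lesssim\lambda^\delta w,\qquad|(x_\nu-y)\cdot\omega^\perp|\lesssim\lambda^\delta\ell .
\]
These points satisfy $||x_\nu-y|-|t_\nu||\lesssim\lambda^{2\delta}w$. By hypothesis, $O(\lambda^{2\delta}ARw)$ points of $F$ have this last property. Each of them is counted for $O(\lambda^\delta)$ directions, and each direction contributes $O(\lambda^{3\delta})$ planks. This proves \eqref{E:mult}.

\emph{Step 4: decoupling.} Let $Y=\bigcup_\nu B_\nu$. Discard the packets for which $\lambda^\delta T$ misses $Y$, and those with $\|v_T\|_\infty<\lambda^{-100}$. Their sum is $O(\lambda^{-50})$ on $Y$. The $L^2$, $L^6$ and $L^\infty$ norms of the remaining packets lie between fixed powers of $\lambda$. So these packets satisfy the decay hypothesis of Theorem \ref{T:dec}, and they fall into $O(\log^2R)$ classes in which $\|v_T\|_6$ and $\|v_T\|_\infty$ are constant up to a factor $2$.

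In a class $\mathbb W$ with $\|v_T\|_\infty\approx a$, estimate \eqref{E:mult} allows us to take $\mathfrak m\lesssim\lambda^{6\delta}A/a$. Cover $Y$ by $O(1)$ families of disjoint $w$-balls and apply Theorem \ref{T:dec}:
\[
\int_Y\Big|\sum_{T\in\mathbb W}v_T\Big|^6\lesssim\lambda^{\eta+12\delta}\frac{A^2}{a^2}\sum_{T\in\mathbb W}a^4\|v_T\|_2^2\lap\lambda^{\eta+12\delta}A^2R^{-1}m_0\,\#F .
\]
The last step uses \eqref{E:pack} and \eqref{E:L2}.

On the other hand, $v$ has frequencies $O(1/w)$ and $\|v\|_\infty\le\lambda^{O(1)}$. Hence $|v(z_\nu)|\gtrsim\alpha$ implies $\int_{B_\nu}|v|^6\gtrsim w^3\alpha^6$. The balls $B_\nu$ overlap $O(\lambda^{2\delta})$ times. Since $\eta$ and $\delta$ are arbitrarily small,
\[
n\,w^3\alpha^6\lap A^2R^{-1}m_0\,\#F .
\]
Substituting the value of $m_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{E:FR} and \eqref{E:FZ}]
Let $x\in E(\alpha,R)$. If $c$ is small, \eqref{E:maj} and \eqref{E:dec} give $r\in[R,2R]$ and a dyadic $w\in[\eps/2,1/2]$ with $|U_w(x,r)|\gtrsim\alpha/\log R$. Splitting an annulus of width $w$ into $O(w/\eps)$ thinner ones, we see from $M1_F(x)\le2\alpha$ that $N(x,s,w)\lesssim\alpha Rw$ for $R/4\le s\le8R$.

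Apply Proposition \ref{P:level} with $A\approx\alpha$, at a level comparable to $\alpha/\log R$. Each grid square contains at most one lattice point, and $\rho\lesssim R^{3\theta-1}$. This gives \eqref{E:FZ}. Each square has area $w^2$, and
\[
w^2\rho\lesssim K^{-1},\qquad w^2\rho^{3/2}\lesssim RK^{-5/2}.
\]
This gives \eqref{E:FR}.
\end{proof}

\section{Incidence Estimates for Thin Annuli}

We turn to \eqref{E:inc} and its variant for lattice centers. Fix a small $\gamma>0$, and let $1\le L\le8R$ be dyadic. An \emph{$(L,k)$-arc with center $x$} is a set $P\subset F$ with $\#P\ge k$ and the following properties.
\begin{enumerate}
\item There is $r\in[R,2R]$ such that all $y\in P$ satisfy $||x-y|-r|\le\eps$ and $y_1-x_1\ge|y_2-x_2|$.
\item The coordinates $y_2$, $y\in P$, are distinct and lie in an interval of length $L$.
\item For every interval $I$ with $|I|\ge1$, we have $\#\{y\in P:y_2\in I\}\le(2|I|/L)^\gamma\#P$.
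\end{enumerate}
Such a set has diameter $O(L)$, and $L\ge k-1$. Let $X(L,k)$ be the set of centers of $(L,k)$-arcs.

\begin{lemma}\label{L:ends}
Let $k_0\ge R^{3\gamma}$ and $k=k_0R^{-2\gamma}$. Then $X(k_0)$ is covered by the $O(\log R)$ sets $X(L,k)$ and their analogues under rotations by right angles.
\end{lemma}

\begin{proof}
A quarter of the points of the annulus lie in one of four sectors, which we take to be the one in (1). There each horizontal line contains $O(1)$ of them. Keep one point on each occupied line, and call the resulting set $P_0$. Choose an interval $I_0$ of dyadic length $L\in[1,8R]$ that maximizes $L^{-\gamma}\#\{y\in P_0:y_2\in I_0\}$. Let $P$ be the part of $P_0$ with $y_2\in I_0$. Maximality gives (3), and also $\#P\gtrsim R^{-\gamma}k_0$.
\end{proof}

In the next two proofs we tile the plane by squares $Q$ of side $L$. We write $X_Q$ for the set of centers of $(L,k)$-arcs that meet $Q$, and $F_Q=F\cap CQ$, with $C$ so large that $F_Q$ contains all these arcs. Since $\sum_Q\#F_Q\lesssim\#F$, it is enough to bound $X_Q$ in terms of $\#F_Q$. We place the origin at the center of $Q$, so that $X_Q\subset B(0,CR)$.

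\begin{lemma}\label{L:slice}
Let $k\ge R^\gamma$. Then
\begin{equation}\label{E:sliceR}
|X(L,k)|\lesssim R^{C\gamma}R^2(\eps/L)^{1/2}k^{-3/2}\#F .
\end{equation}
If $L\ge K$, then also
\begin{equation}\label{E:sliceZ}
\#(X(L,k)\cap\Z^2)\lesssim R^{C\gamma}R^{3/2}k^{-3/2}\#F .
\end{equation}
\end{lemma}

\begin{proof}
Take $\delta=\eps/L$ for \eqref{E:sliceR} and $\delta=1/R$ for \eqref{E:sliceZ}. In both cases $R^{-2}\lesssim\eps/L\le\delta\lesssim1/L$.

Fix $a$ and consider centers $x=(a,b)\in X_Q$. Every point $y$ of an arc with this center satisfies
\[
|y|^2-2ay_1=2by_2+(r^2-|x|^2)+O(R\eps).
\]
For a large constant $C_1$ define
\[
\Phi_a(y)=\Big(\frac{y_2}{C_1L},\ \frac{|y|^2-2ay_1}{C_1RL}\Big).
\]
This map does not depend on $b$. It sends $F_Q$ into $B(0,\frac12)$, and it sends the arc to within $\delta$ of a line of slope $2b/R$.

Choose a maximal $C\delta R$-separated set of admissible values of $b$, and let $n$ be its cardinality. The corresponding $n$ lines have $\delta$-separated directions. Shade each line by the $\delta$-balls centered at its points that have the same first coordinate as some $\Phi_a(y)$, $y\in P$. By (2) these centers are $\gtrsim1/L\gtrsim\delta$ apart. The shading therefore has measure comparable to $\delta^2\#P$, which is at least $k\delta^2$.

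Since $1/L\lesssim R^{-\gamma}\lesssim\delta^{\gamma/2}$, property (3) gives the two-ends hypothesis of Theorem \ref{T:WW} with $\eta_1=\gamma/2$ and $\eta_2=\gamma^2/2$. All the shadings lie within $2\delta$ of $\Phi_a(F_Q)$. Hence
\[
\delta^2\#F_Q\gtrsim\delta^{C\gamma}(k\delta)^{1/2}\,nk\delta^2,
\]
so that $n\lesssim R^{C\gamma}\delta^{-1/2}k^{-3/2}\#F_Q$.

The admissible values of $b$ have measure $O(\delta Rn)$. In the lattice case, where $\delta R=1$, there are $O(n)$ of them. Integrate or sum over $|a|\lesssim R$.
\end{proof}

An arc of length $L$ is expected to contain about $\eps L$ lattice points. An arc with many more must be nearly tangent to a short integer vector, and this restricts its center.

\begin{lemma}\label{L:res}
There is a constant $C_0$ such that, if $k\ge R^\gamma$ and $k\ge C_0\eps L$, then
\[
|X(L,k)|\lap R^2\eps\,k^{-2}\#F .
\]
\end{lemma}

\begin{proof}
We prove the two bounds
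\begin{equation}\label{E:two}
|X_Q|\lesssim\frac{R^2\eps}{Lk^2}(\#F_Q)^2,\qquad|X_Q|\lap\frac{R^2\eps L}{k^2}.
\end{equation}
The lemma follows by taking their geometric mean.

By (3), an arc contains at least $k^2/2$ ordered pairs $(y,y')$ with $|y-y'|\gtrsim_\gamma L$. The center satisfies $||x-y|^2-|x-y'|^2|\lesssim R\eps$. For a fixed pair, this confines $x$ to a strip of width $O(R\eps/L)$ and length $O(R)$. Double counting gives the first bound in \eqref{E:two}.

For the second, let $x\in X_Q\setminus\{0\}$ and $\omega=-x/|x|$. Put $\ell=\min\{L,K^{1/2}\}$. Let $\Gamma$ be a piece of the circle about $x$, of length $O(L)$, that extends a distance $\ell$ beyond the radial projections of the points of $P$. Its normals $\omega(s)$, parametrized by arc length, lie within $O(L/R)$ of $\omega$.

Consider the rectangle centered at $\Gamma(s)$ with side $C\eps$ along the normal and side $C\ell$ along the tangent. Since $\ell^2/R\le\eps$, each $y\in P$ lies in this rectangle for a set of $s$ of measure at least $\ell$. So \eqref{E:rect} gives
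\[
k\lesssim\eps\int_\Gamma m(\omega(s);\eps,\ell)\,ds .
\]
The vector $j=0$ contributes $O(\eps L)$. Group the other vectors by their dyadic size $J\lesssim1/\eps$, and put
\[
a_J=\min\Big\{L,\frac R{J\ell}\Big\},\qquad\Delta_J=\frac LR+\frac1{J\ell}.
\]
Then $a_J\Delta_J\lesssim L/(J\ell)$. A vector $j$ of size $J$ is counted for a set of $s$ of measure $O(a_J)$. It is never counted unless the line $\R j$ makes an angle $O(\Delta_J)$ with $\omega$. The relevant $j$ thus lie in a rectangle centered at the origin, with sides $O(J)$ and $O(J\Delta_J)$.

If the lattice points of this rectangle are not collinear, there are $O(J^2\Delta_J)$ of them. They then contribute $O(\eps a_JJ^2\Delta_J)=O(\eps JL/\ell)$. The sum over all such $J$ is $O(L/\ell)$. This is $O(1+\eps L)$, because $\theta<\frac13$ gives $K^{1/2}\ge1/\eps$.

Suppose $C_0$ is large. Then for some $J$ the relevant vectors are multiples of a single primitive vector $v$, and they contribute $\gtrsim k/\log R$. There are $O(J/|v|)$ such multiples, so
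\[
|v|\lap\eps a_JJ/k,
\]
and $\omega$ lies within $O(\Delta_J)$ of $\pm v/|v|$. For each $J$, the set of such $\omega$ has measure
\[
\lap\Big(\frac{\eps a_JJ}k\Big)^2\Delta_J\lesssim\frac{\eps a_JJ}\ell\cdot\frac{\eps L}{k^2}.
\]
The factor $\eps a_JJ/\ell$ is bounded. It is at most $\eps J$ if $\ell=L$, and at most $\eps R/\ell^2=1$ if $\ell=K^{1/2}$. Summing over $J$ and using polar coordinates for $x$, we obtain the second bound in \eqref{E:two}.
\end{proof}

\begin{proof}[Proof of \eqref{E:inc}]
By Lemma \ref{L:ends}, it suffices to show that
\[
|X(L,k)|\lesssim R^{C\gamma}R^2\eps k^{-2}\#F\qquad(k\ge R^\gamma).
\]
If $k\ge C_0\eps L$, this is Lemma \ref{L:res}. Otherwise $\eps/L\lesssim\eps^2/k$, and it follows from \eqref{E:sliceR}.
\end{proof}

\section{Maximal Estimates on $\R^2$}

We now prove the bound in Theorem \ref{T:R}. Recall that $M1_F\lesssim1$. By the Marcinkiewicz theorem for restricted weak types \cite[Chapter V]{SW}, it is enough to show that
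\begin{equation}\label{E:goalR}
|\{M1_F>\alpha\}|\lesssim\alpha^{-p}\#F\qquad(p_\theta<p<\infty,\ 0<\alpha\lesssim1).
\end{equation}
We decompose the level set dyadically. By \eqref{E:cover} and \eqref{E:low}, it then remains to prove $\sum_R|E(\alpha,R)|\lesssim\alpha^{-p}\#F$.

Suppose first that $K\ge\alpha^{-2}$, so that $\alpha\ge R^{-1/2}$. Since $R=K^{p_\theta/2}$ and $2<p_\theta<3$, estimate \eqref{E:FR} gives
\[
|E(\alpha,R)|\lap\Big(\frac{\alpha^{-2}}{K\alpha^2}+\frac{\alpha^{-p_\theta}}{(K\alpha^2)^{(5-p_\theta)/2}}\Big)\#F\lesssim\frac{\alpha^{-p_\theta}}{K\alpha^2}\,\#F .
\]
The sum over these $R$ is $O(\alpha^{-p}\#F)$ for every $p>p_\theta$.

Now suppose that $K<\alpha^{-2}$, so that $R\le\alpha^{-3}$. If $\alpha K\le R^{3\gamma}$, then \eqref{E:triv} applies, and
\begin{equation}\label{E:small}
R^2=K^{p_\theta}\le R^{9\gamma}\alpha^{-p_\theta}.
\end{equation}
If $\alpha K>R^{3\gamma}$, then \eqref{E:inc} gives
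\[
|E(\alpha,R)|\lesssim R^{C\gamma}\eps^{-1}\alpha^{-2}\#F=R^{C\gamma}K^{p_\theta/2-1}\alpha^{-2}\#F\le R^{C\gamma}\alpha^{-p_\theta}\#F .
\]
In either case the sum over $R\le\alpha^{-3}$ is $O(\alpha^{-p_\theta-C\gamma}\#F)$. Taking $\gamma$ small proves \eqref{E:goalR}.

\section{Maximal Estimates on $\Z^2$}

We next prove the bound in Theorem \ref{T:Z}. Write $q=q_\theta$ and fix $q<p<\infty$. As in \S6, it suffices to show that
\[
\sum_R\#(E(\alpha,R)\cap\Z^2)\lesssim\alpha^{-p}\#F .
\]
We split the sum at $R=\alpha^{-\kappa}$, where
\[
\kappa=\frac{2(5-q)}{3(1-3\theta)} .
\]
Each of the two possible values of $q$ gives $\kappa\ge\frac43$.

Let $R\ge\alpha^{-\kappa}$. Then $\alpha\ge R^{-3/4}$, so \eqref{E:FZ} applies. Its right side decays geometrically in $R$. At $R=\alpha^{-\kappa}$ we have $R^{3\theta-1}=\alpha^{2(5-q)/3}$, and its two terms become
\[
\alpha^{-(2+2q)/3}\qquad\text{and}\qquad\alpha^{-q}.
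\]
Since $q>2$, these scales contribute $O(\alpha^{-p}\#F)$.

Let $R<\alpha^{-\kappa}$. Every factor $R^{C\gamma}$ is now at most $\alpha^{-C\kappa\gamma}$, and there are $O(\log(2+1/\alpha))$ such scales. If $\alpha K\le R^{3\gamma}$, we use \eqref{E:triv} and \eqref{E:small}. Otherwise Lemma \ref{L:ends} reduces us to counting the lattice points in $X(L,k)$, where $k=\alpha KR^{-2\gamma}$.

If $L\ge K$, then \eqref{E:sliceZ} gives
\[
\#(X(L,k)\cap\Z^2)\lesssim R^{C\gamma}R^{3\theta/2}\alpha^{-3/2}\#F\le R^{C\gamma}\alpha^{-\frac32-\frac{\theta(5-q)}{1-3\theta}}\#F .
\]
The inequality $\frac32+\frac{\theta(5-q)}{1-3\theta}\le q$ is equivalent to $q\ge\frac{3+\theta}{2-4\theta}$, which holds.

If $L<K$, we compare with real centers. Let $x\in\Z^2$ be the center of an $(L,k)$-arc $P$, and let $x'\in x+[0,1)^2$. The function $y\mapsto|x'-y|-|x-y|$ has gradient $O(1/R)$ on the half-plane $y_1-x_1\ge R/2$, which contains $P$. It therefore varies by $O(L/R)=O(\eps)$ on $P$. So $P$ lies within $O(\eps)$ of a circle about $x'$ of radius comparable to $R$, and
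\[
M1_F(x')\gtrsim k/K=\alpha R^{-2\gamma}.
\]
The unit squares $x+[0,1)^2$ are disjoint. Hence \eqref{E:goalR}, with an exponent $p_1\in(q,p)$, gives
\[
\#(X(L,k)\cap\Z^2)\lesssim R^{C\gamma}\alpha^{-p_1}\#F .
\]
Summing over $L$ and $R$, and taking $\gamma$ small, completes the proof.

\section{Pointwise Convergence}

Here we prove Corollary \ref{C:erg}. Write $T^y=T_1^{y_1}T_2^{y_2}$, and let $A_rf$ be the average in the statement. Theorem \ref{T:Z} and Calder\'on's transference principle \cite{Ca} give the maximal inequality on $L^p$. We may therefore assume that $f=1_B$ for a measurable set $B$. Since $B$ may be replaced by its complement, it is enough to prove that $\limsup_rA_rf\le\mathbb E(f|\mathcal I)$ almost everywhere.

Fix a small $\tau>0$. Choose $c_\tau\in(0,1)$ so that $\phi_{c_\tau\eps}$ has mass at least $1-\tau$ in the ball of radius $\tau(2R)^{-\theta}$. For $r\in[R,2R]$ let
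\[
D_r=\{u\in\R^2:\ ||u|-r|\le(1+\tau)r^{-\theta}\}.
\]
Then $1_{D_r}*\phi_{c_\tau\eps}\ge1-\tau$ on $S_r$, and $|D_r|\sim(1+\tau)\#S_r$. Also $|D_r|^{-1}1_{D_r}$ is an average of measures $\sigma_s$ with $R/2\le s\le4R$. Consequently,
\begin{equation}\label{E:erg}
A_rf(z)\le\Big(\frac{1+\tau}{1-\tau}+o(1)\Big)\sup_{R/2\le s\le4R}\sum_yf(T^yz)\,\sigma_s*\phi_{c_\tau\eps}(y).
\end{equation}
Decompose the kernel as in \eqref{E:dec}, with $c_\tau\eps$ in place of $\eps$. For large $R$, all the widths $w$ that occur exceed $R^{-1/3}$.

By \eqref{E:Sier}, the second condition of Proposition \ref{P:level} holds for every $x$, with $A\approx1$. Put $a=(1-3\theta)/9$. The proposition shows that $\sup_s|U_w(x,s)|\ge R^{-a}$ for only
\[
\lap R^{3\theta-1+7a}\#F=R^{-2a}\#F
\]
lattice points $x$. Apply this to $F=\{y\in\Z^2\cap[-n,n]^2:T^yz\in B\}$, integrate in $z$, and let $n\to\infty$. It follows that the piece of the sum in \eqref{E:erg} with index $w$ is $O(R^{-a})$, uniformly in $s$, outside a set of probability $O(R^{-a})$. There are $O(\log R)$ pieces. By the Borel--Cantelli lemma, their total tends to zero almost everywhere.

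The remaining kernel is $\sigma_s*\phi_{c_\tau\eps}*h$, and $\phi_{c_\tau\eps}*h\to h$ in the Schwartz topology. So it remains to show that
\begin{equation}\label{E:last}
\lim_{s\to\infty}\sum_yf(T^yz)\,\sigma_s*h(y)=\mathbb E(f|\mathcal I)(z)
\end{equation}
almost everywhere. The function $G(z,u)=\sum_yf(T^yz)h(u-y)$ satisfies $G(z,u+j)=G(T^jz,u)$ for $j\in\Z^2$. It is thus a bounded function on the suspension of the $\Z^2$-action, on which $\R^2$ acts by translating $u$. Since $\int h=1$, its conditional expectation on the invariant sets is $\mathbb E(f|\mathcal I)(z)$.

Lacey \cite{La} proved that the circular averages of a bounded function under a measure preserving $\R^2$-action converge almost everywhere to this conditional expectation. Hence
\[
\int G(z,u+u')\,d\sigma_s(u')\to\mathbb E(f|\mathcal I)(z)
\]
for almost every $(z,u)$. These averages are Lipschitz in $u$, uniformly in $s$. So for almost every $z$ they also converge at $u=0$, which is \eqref{E:last}. Letting $\tau\to0$ along a sequence in \eqref{E:erg} finishes the proof.

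\section{Counterexamples}

The following proposition completes the proofs of Theorems \ref{T:Z} and \ref{T:R}.

\begin{prop}
If $p\le\frac2{1-\theta}$, then $M$ maps $\ell^p(\Z^2)$ into neither $\ell^p(\Z^2)$ nor $L^p(\R^2)$.
\end{prop}

\begin{proof}
Take $f=1_{\{0\}}$ and $r=|x|$. Then $Mf(x)\ge|x|^{\theta-1}$ for $|x|\ge1$. The $p$-th power of this function is summable, or integrable, only if $p(1-\theta)>2$.
\end{proof}

The exponent $p_\theta$ is also forced by a second configuration, which has no counterpart in $\R^2$. It shows that \eqref{E:inc} is sharp up to the factor $R^{C\gamma}$.

\begin{prop}
Let $k=\lfloor K^{1/2}/10\rfloor$, $\alpha=k/(2K)$ and $F=\{1,\dots,k\}\times\{0\}$. For large $R$,
\[
|X(k)|\gtrsim R^2\eps k^{-2}\#F,\qquad\#\{x\in\Z^2:M1_F(x)\ge\alpha\}\gtrsim\alpha^{-p_\theta}\#F .
\]
\end{prop}

\begin{proof}
If $x\in[0,k]\times[R,2R]$ and $y\in F$, then
\[
0\le|x-y|-x_2\le k^2/(2R)\le(2R)^{-\theta}.
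\]
So this rectangle lies in $X(k)$, and $M1_F\ge\alpha$ on it. Its area and its number of lattice points are both comparable to $R\,\#F$. Finally, $R\approx R^2\eps k^{-2}\approx\alpha^{-p_\theta}$.
\end{proof}

\end{document}
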